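\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\kbar}{\overline{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}
\title{Levin's Siegel-type conjecture for integral points of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
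Let $D_1,\ldots,D_q$ be ample effective divisors on a projective variety over a number field, at most $m$ of which pass through any point. Levin conjectured that if $q>2dm$, then every set of integral points of degree at most $d$ on their complement is finite. We prove this for all $d\geq d_0(m)$, together with the corresponding conjecture on Zariski density for divisors of positive Iitaka dimension. The bound $2dm$ is sharp. The divisors may have common components and unrelated numerical classes.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety over a number field $k$, let $D=D_1+\cdots+D_q$ be a sum of effective Cartier divisors on $X$, and fix a finite set $S$ of places of $k$ that includes the archimedean ones. Suppose first that $X$ is a curve and that the $D_i$ are distinct points. By Siegel's theorem, sets of $k$-rational $(D,S)$-integral points are finite as soon as $q>2$. If the points may range over all extensions of $k$ of degree at most $d$, the condition becomes $q>2d$. This follows from an inequality of Vojta \cite{V92} (see \cite[Cor.~14.14]{L09}), and the curves with infinitely many such points are classified in \cite{L16}. Levin \cite[\S 5.2]{L09} proposed the following extension to all dimensions, in which $\kappa$ denotes the Iitaka dimension.

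\begin{conjecture}[Levin]\label{conj}
Suppose that no point of $X$ lies on more than $m$ of the divisors $D_i$, and that $q>2dm$. Let $R$ be a set of $(D,S)$-integral points with $[k(P):k]\leq d$ for all $P\in R$.
\begin{enumerate}
\item If $\kappa(D_i)>0$ for all $i$, then $R$ is not Zariski dense in $X$.
\item If every $D_i$ is ample, then $R$ is finite.
\end{enumerate}
\end{conjecture}

For each $m$, we prove the conjecture in all but finitely many degrees.

\begin{theorem}\label{main}
For every positive integer $m$ there is an effectively computable integer $d_0(m)$ such that both parts of Conjecture \ref{conj} hold whenever $d\geq d_0(m)$.
\end{theorem}

The threshold does not depend on $X$, $D$, $k$ or $S$. For divisors in general position the theorem reads as follows.

\begin{corollary}\label{cor}
Let $X$ be a projective variety of dimension $n$ over a number field and let $d\geq d_0(n)$. On the complement of $2dn+1$ ample effective divisors in general position on $X$, every set of integral points of degree at most $d$ is finite.
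\end{corollary}

Neither statement holds with one divisor fewer (Example \ref{sharp}). For arbitrary $d$, Theorem \ref{main} gives both conclusions when $q>2m\max\{d,d_0(m)\}$. We do not prove the conjecture for $d<d_0(m)$, and in particular not for $d=1$.

For arbitrary ample divisors, Levin \cite[\S 6]{L09} proved finiteness when $q>2d^2m\dim X$. This is the best earlier bound that we know of in this generality. Better bounds are available under additional hypotheses. If the $D_i$ are numerically proportional, then so are the divisors that they define on a symmetric power of $X$. One can then use Vojta's theorem on semiabelian varieties, as in \cite{NW,L16}, or inequalities of Schmidt--Nochka type \cite{L14,HL,NC}. For $d=1$, Autissier \cite{A11} proved that integral points are not dense outside $2\dim X$ ample divisors which intersect properly, provided that $\dim X\geq2$. A finiteness statement, however, concerns every subvariety of $X$, and on a subvariety the divisors may share components in an essentially arbitrary way. This is the main difficulty in Conjecture \ref{conj}.

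The proof follows the approach to integral points through the Subspace Theorem, introduced by Corvaja and Zannier \cite{CZ02,CZ04} and developed in \cite{L09,A09,A11,RV}. A point of degree $d$ is usually turned into a rational point by taking symmetric functions of its conjugates \cite{CZ04,L09,L14,L16}. We take determinants instead, and use the semistability theorem of Faltings and W\"ustholz \cite{FW}. This reduces the problem to finding a divisor $L=\sum a_iD_i$ such that, along every valuation, few sections of the multiples of $L$ vanish to low order. As in \cite{A09}, the weights $a_i$ come from Brouwer's fixed point theorem. The hypothesis $q>2dm$ leaves a relative margin of only $1/(2dm)$, so the volumes involved must be computed to second order in $1/d$. We show that if no suitable weights existed, then all but boundedly many of the divisors would fall into clusters sharing almost all of their degree. The Hodge index theorem would then produce a point on more than $m$ of the divisors.

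Sections \ref{sdef} and \ref{stools} contain the definitions and the results that we quote. In Section \ref{smain} we deduce Theorem \ref{main} from the existence of suitable weights, which is proved in Section \ref{sweights}. Section \ref{sopen} contains an example and two questions.

\section{Definitions}\label{sdef}

Varieties are geometrically integral. For each place $v$ of $k$ we normalize $|\cdot|_v$ as in \cite{BG}, so that the product formula holds, and fix an extension to $\kbar$. We write $h$ for the absolute logarithmic height. An element of $\kbar$ is an \emph{$S$-integer} if it is integral over $\mathcal{O}_{k,S}$. For sets of $(D,S)$-integral points, see \cite[\S\S 3, 7]{L09}. We use only two of their properties. They remain integral under finite extensions of $k$ and under pull-back. Moreover, every regular function on $X\setminus\Supp D$ has a nonzero constant multiple whose values on such a set are $S$-integers.

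Let $K$ be the function field of a variety of dimension $n\geq 1$ over $k$. A \emph{model} is a nonsingular projective variety with function field $K$. A \emph{divisor} is an $\mathbb{R}$-divisor defined over $k$ on some model, identified with its pull-backs to higher models. A \emph{valuation} is a real valuation $\nu$ of $K$ that is trivial on $k$. The number $\nu(G)$ is defined by local equations of the divisor $G$ at the center of $\nu$.

Given $\mathbb{Q}$-divisors $G_1,\ldots,G_r$, there is a model on which any two of them are comparable near each point. On such a model we define $\min G_j$ and $\max G_j$ coefficientwise, and we put $G^+=\max(G,0)$. These operations commute with pull-back and with valuations. A maximum of nef divisors is nef, because near the generic point of any curve it equals one of the $G_j$, and it exceeds that $G_j$ by an effective divisor. Hence a minimum of nef divisors is a difference of nef divisors:
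\begin{equation}\label{minmax}
\min_j G_j=\sum_jG_j-\max_l\sum_{j\neq l}G_j.
\end{equation}

\begin{definition}
Let $(f_i)_{i\in I}$ be a finite family of nonconstant functions generating $K$ over $k$. On a model where they are all morphisms to $\mathbb{P}^1$, put $D_i=f_i^*(\infty)$. The family is an \emph{$m$-system} if no point lies on more than $m$ of the $D_i$.
\end{definition}

A nonempty subfamily $(f_i)_{i\in F}$ of an $m$-system is an $m$-system in the field $K_F$ that it generates. Each $D_i$ is nef, and $D_i^2$ is numerically trivial. If $|B|=n$, then $\prod_{j\in B}D_j$ equals $[K:K_B]$ when $(f_j)_{j\in B}$ is a transcendence basis, and is zero otherwise. It follows that $n\leq m$, and that $L=\sum a_iD_i$ is nef and big for all positive rational $a_i$.

\begin{definition}
For such an $L$ and a valuation $\nu$, put
\[
\Phi_\nu(t)=\limsup_{r\to\infty}\frac{\codim\{g\in H^0(rL)\mid \nu(g)+r\nu(L)\geq rt\}}{h^0(rL)},
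\]
where $H^0(rL)\subset K$ and $r$ runs through the multiples of a common denominator of the $a_i$. If $s=\nu(L)>0$, put
\[
\Theta(L,\nu)=\frac1{2s}\int_0^{2s}\Phi_\nu(t)\,dt.
\]
\end{definition}

If $G$ is an effective divisor with $\nu(G)\geq t$, then
\begin{equation}\label{phivol}
\Phi_\nu(t)\leq 1-\vol(L-G)/L^n.
\end{equation}

\section{The Subspace Theorem, filtrations and volumes}\label{stools}

Our only Diophantine input is the Subspace Theorem \cite[Th.~7.2.2]{BG}. For $x\in k^\ell\setminus\{0\}$ put $|x|_v=\max_i|x_i|_v$ and $H(x)=\prod_v|x|_v$.

\begin{theorem}[Schmidt, Schlickewei]\label{subspace}
Let $\ell\geq2$ and $c>0$. For each $v\in S$ let $\xi_{v,1},\ldots,\xi_{v,\ell}$ be independent linear forms on $k^\ell$. Then the nonzero solutions $x\in k^\ell$ of
\[
\prod_{v\in S}\prod_{l=1}^\ell\frac{|\xi_{v,l}(x)|_v}{|x|_v}<H(x)^{-\ell-c}
\]
lie in finitely many proper subspaces.
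\end{theorem}

A \emph{filtration} of a finite-dimensional $k$-vector space $V\neq0$ is a function $F:V\setminus\{0\}\to\mathbb{R}$ such that every set $\{F\geq t\}\cup\{0\}$ is a subspace. Its \emph{mean} is the average of $F$ over a basis adapted to these subspaces. Suppose that $V$ carries filtrations $F_v$, $v\in S$. Its \emph{slope} $\mu(V)$ is the sum of their means. Subspaces, quotients and tensor products inherit filtrations. The space $V$ is \emph{semistable} if no nonzero subspace has larger slope, or equivalently if no nonzero quotient has smaller slope. A subspace of maximal slope is semistable. For the next theorem see \cite[\S 4]{FW} and \cite[Th.~0.7]{An}.

\begin{theorem}[Faltings, W\"ustholz]\label{tensor}
If $V$ is semistable, then $V^{\otimes\rho}$ is semistable of slope $\rho\mu(V)$.
\end{theorem}

We also need some standard inequalities in dimension $n$.

\begin{theorem}\label{ineq}
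\begin{enumerate}
\item If $G_1,G_2,M$ are nef and $\Pi$ is a product of $n-2$ nef divisors, then $(G_1G_2\Pi)(M^2\Pi)\leq2(G_1M\Pi)(G_2M\Pi)$.
\item If $G,M$ are nef and $1\leq r\leq n$, then $(G^rM^{n-r})(M^n)^{r-1}\leq(GM^{n-1})^r$.
\item If $M$ is ample and $G$ is arbitrary, then $\vol(G)(M^n)^{n-1}\leq\max(GM^{n-1},0)^n$.
\item If $n\geq2$, $M$ is ample, $Y$ is a nonsingular irreducible very ample divisor and $c>0$, then
\[
\vol(M-cY)\geq M^n-n\int_0^c\vol\bigl((M-tY)|_Y\bigr)\,dt.
\]
\end{enumerate}
\end{theorem}

Part (a) is the Hodge index inequality for $M$ and a suitable positive combination of $G_1$ and $G_2$. Part (b) is the Khovanskii--Teissier inequality \cite[\S 1.6]{Laz}, and (c) follows from (b) and Fujita approximation \cite[\S 11.4]{Laz}. Part (d) follows from the formula for the derivative of the volume in terms of restricted volumes \cite[\S 4.3]{LM}.

\section{Proof of the main theorem}\label{smain}

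Theorem \ref{main} is a consequence of the following two results, the first arithmetic and the second geometric.

\begin{theorem}\label{criterion}
Let $(f_i)_{i\in I}$ be an $m$-system and let $L=\sum a_iD_i$ with $a_i\in\mathbb{Q}_{>0}$. Suppose that there is $\theta<1/(2d)$ such that $\Theta(L,\nu)\leq\theta$ for every valuation with $\nu(L)>0$. Then the points of degree at most $d$ at which all the $f_i$ take $S$-integer values are not Zariski dense.
\end{theorem}

\begin{theorem}\label{weights}
There is an effectively computable $d_0(m)$ with the following property. If $d\geq d_0(m)$, then every $m$-system with $2dm+1$ members has a nonempty subfamily which, with suitable weights, satisfies the hypothesis of Theorem \ref{criterion}.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
For (a), we may assume that $q=2dm+1$, that $X$ is nonsingular, and that each $D_i$ is defined over $k$. As $\kappa(D_i)>0$, there is a nonconstant regular function $f_i$ on $X\setminus\Supp D_i$. After scaling, it takes $S$-integer values on $R$. These functions form an $m$-system in the field that they generate. Let $F$ index the subfamily given by Theorem \ref{weights}. If $R$ were dense, its image in a model of $K_F$ would be dense, contrary to Theorem \ref{criterion}.

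For (b), suppose that the Zariski closure of $R$ has a component of positive dimension. After extending $k$, this component is defined over $k$. The restrictions of the $D_i$ to it are ample and effective, which contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that the points are dense. Choose a sequence of them, all of the same degree $e\leq d$, with only finitely many terms in each proper closed subset. Let $P$ denote a general term and $P_1,\ldots,P_e$ its conjugates, and put $h=\sum_ih(f_i(P))$. By Northcott's theorem $h\to\infty$. For $g\in K^*$ we have $\log|g(P_j)|_v=O(h)$. Since $K$ is countable, we may pass to a subsequence on which the limits
\[
\nu_{v,j}(g)=-\lim h^{-1}\log|g(P_j)|_v\qquad(v\in S,\ 1\leq j\leq e,\ g\in K^*)
\]
exist. They define valuations. The $f_i(P)$ are $S$-integers, so $\sum_{v,j,i}\nu_{v,j}(D_i)=e$. Hence the numbers $s_{v,j}=\nu_{v,j}(L)\geq 0$ have a positive sum $\sigma$.

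On $H^0(rL)$ consider the filtrations
\[
F_v(g)=\min\Bigl\{0,\ \min_j\bigl(\nu_{v,j}(g)-rs_{v,j}\bigr)\Bigr\}.
\]
For $y\geq0$, the subspace $\{F_v\geq-ry\}$ is the intersection over $j$ of the subspaces $\{\nu_{v,j}+rs_{v,j}\geq r(2s_{v,j}-y)\}$. Its codimension is at most the sum of their codimensions. Integrating over $y$ and using Fatou's lemma, we get
\[
\liminf_{r\to\infty}\frac{\mu(H^0(rL))}{r}\geq-\sum_{v,j}\int_0^{2s_{v,j}}\Phi_{\nu_{v,j}}(t)\,dt\geq-2\theta\sigma>-\frac\sigma e.
\]
We may therefore fix $r$ and a semistable subspace $V\subset H^0(rL)$ with $\mu(V)>-r\sigma/e$. The elements of $V$ are integral over $k[f_i:i\in I]$. So $V$ has a basis, which we fix, whose values at the points $P$ are $S$-integers.

After passing to a subsequence, the image $W$ of the evaluation map $V\to k(P)$ has constant dimension $\rho\geq1$ over $k$. Choose a $k$-basis of $W$, and use it to define a nonzero $k$-linear form
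\[
x_P:V^{\otimes\rho}\to\textstyle\bigwedge^\rho W\cong k.
\]
For a $\rho$-tuple $J$ of $k$-embeddings of $k(P)$ in $\kbar$, let $\Delta_J$ be the determinant of the images of the chosen basis. Then
\begin{equation}\label{det}
x_P(g_1\otimes\cdots\otimes g_\rho)\,\Delta_J=\det\bigl(g_l(P_j)\bigr)_{l\leq\rho,\ j\in J}.
\end{equation}
Some $\Delta_J$ is nonzero. Let $\mathcal J$ be the Galois orbit of such a tuple, so that $\Delta=\prod_{J\in\mathcal J}\Delta_J$ lies in $k^*$. By transitivity, each embedding occurs in exactly $\rho|\mathcal J|/e$ of the tuples in $\mathcal J$. Put $\|\xi\|_v=|x_P(\xi)|_v|\Delta|_v^{1/|\mathcal J|}$. Multiplying \eqref{det} over $\mathcal J$, we find for $v\in S$ that
\begin{equation}\label{small}
\log\|\xi\|_v\leq-\Bigl(F_v(\xi)+\frac{\rho r}e\sum_js_{v,j}+o(1)\Bigr)h
\end{equation}
whenever $\xi$ is a tensor product of members of a basis adapted to $F_v$. By the triangle inequality, \eqref{small} then holds for every fixed $\xi\neq0$. For $v\notin S$, the same product shows that $\|\xi\|_v\leq1$ whenever $\xi$ is a tensor product of members of the fixed basis of $V$.

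Pass to a subsequence for which the span of the forms $x_P$ has the least possible dimension $\ell$. Every proper subspace of this span then contains only finitely many terms. The span is dual to a quotient $Q$ of $V^{\otimes\rho}$, and $\mu(Q)\geq\rho\mu(V)>-\rho r\sigma/e$ by Theorem \ref{tensor}. For $v\in S$ choose a basis $\xi_{v,1},\ldots,\xi_{v,\ell}$ of $Q$ adapted to $F_v$. By \eqref{small} there is $c>0$ such that eventually
\[
\prod_{v\in S}\prod_l\|\xi_{v,l}\|_v\leq\exp(-ch).
\]
As coordinates of $x_P$ use tensor products of members of the fixed basis whose images form a basis of $Q$. Put $\|x_P\|_v=|x_P|_v|\Delta|_v^{1/|\mathcal J|}$. The product formula gives $H(x_P)\leq\prod_{v\in S}\|x_P\|_v\leq\exp(O(h))$. Therefore, for some $c'>0$,
\[
\prod_{v\in S}\prod_l\frac{|x_P(\xi_{v,l})|_v}{|x_P|_v}\leq\exp(-ch)H(x_P)^{-\ell}<H(x_P)^{-\ell-c'}.
\]
If $\ell\geq2$, this contradicts Theorem \ref{subspace}. If $\ell=1$, the left-hand side is a positive constant, and the first inequality is already impossible.
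\end{proof}

\section{Choosing the weights}\label{sweights}

In this section we prove Theorem \ref{weights}. Put
\[
\eps=\frac1{2d},\qquad\eta=\delta^4,
\]
where $\delta>0$ is a rational number that is sufficiently small in terms of $m$, and $d$ is sufficiently large in terms of $m$ and $\delta$. The constants in $O(\cdot)$ depend only on $m$, and those in $O_\delta(\cdot)$ only on $m$ and $\delta$. All of them are effective.

Fix an $m$-system and positive rational weights $a=(a_i)_{i\in I}$. Write
\[
A_i=a_iD_i,\qquad L=\sum_{i\in I}A_i,\qquad A_C=\sum_{j\in C}A_j,\qquad A^B=\prod_{j\in B}A_j.
\]
For divisors $G,G_1,\ldots,G_r$ and a subset $C\subset I$ put
\[
\br{G_1\cdots G_r}=\frac{n!}{(n-r)!}\,\frac{G_1\cdots G_rL^{n-r}}{L^n},\qquad[G]_C=\frac{n\,G(L-A_C)^{n-1}}{L^n},\qquad\pi_i=\br{A_i},
\]
the first expression being zero if $r>n$. If $G$ is effective, then $0\leq[G]_C\leq\br G$. For nef divisors, Theorem \ref{ineq} gives
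\begin{equation}\label{hodge}
\br{G_1G_2}\leq2\br{G_1}\br{G_2},\qquad\br{G^r}\leq\br G^r.
\end{equation}
We say that $G$ has \emph{size} at most $\rho$ if $G=M_1-M_2$ with $M_1,M_2$ nef and $\br{M_1+M_2}\leq\rho$. The first lemma is a variant of Autissier's estimates for dimensions of linear systems \cite{A09}.

\begin{lemma}\label{morse}
If $G$ has size at most $\rho\leq1$, then
\[
1-\vol(L-G)/L^n\leq\br G-\tfrac12\br{G^2}+O(\rho^3).
\]
\end{lemma}

\begin{proof}
The case $n=1$ is clear. For $n\geq2$ put $M=L+M_2$, $\alpha=M^{n-1}M_1$ and $\beta=M^{n-2}M_1^2$. We claim that
\[
\vol(M-M_1)\geq M^n-n\alpha+\binom n2\beta-\frac{n^3\alpha^3}{(M^n)^2}.
\]
By continuity we may assume that $M$ is ample and $M_1\equiv cY$, with $Y$ as in Theorem \ref{ineq}(d). Part (c) of that theorem, applied on $Y$, gives for $0\leq t\leq1$
\[
c\vol\bigl((M-tM_1)|_Y\bigr)\leq\alpha\max(1-t\beta/\alpha,0)^{n-1}\leq\alpha-(n-1)t\beta+n^2\beta^2/\alpha.
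\]
Since $\beta\leq\alpha^2/M^n$, the claim follows from (d). Now expand $M=L+M_2$. By \eqref{hodge}, the terms of degree at least three in $M_1,M_2$ contribute $O(\rho^3L^n)$.
\end{proof}

We next describe the obstruction to the hypothesis of Theorem \ref{criterion} in terms of intersection numbers. For $i\in C\subset I$ and rational $\kappa\geq1$, put
\[
p_i(C,\kappa)=\br{A_C}-\sum_{j\in C}[(A_j-\kappa A_i)^+]_C.
\]
This is nondecreasing in $\kappa$, and the term $j=i$ vanishes.

\begin{definition}
A \emph{pattern} consists of sets $\emptyset\neq C\subset J\subset I$ with $|J|\leq m$ and positive rational numbers $\omega_j$, $j\in J$, such that $\sum_{j\in C}\omega_j=1$, $\omega_j\geq\eta$ on $C$, and $\omega_j\leq2\eta$ on $J\setminus C$. To a pattern we attach the divisors
\[
N=\min_{j\in C}A_j/\omega_j,\qquad H=\sum_{j\in J\setminus C}\min(A_j,\omega_jN).
\]
The pattern is a \emph{$c$-witness} for the index $i$ if $i\in C$, $\omega_i\geq\delta$, $\pi_j<3\eps$ for all $j\in J$, and
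\begin{align}
\br N+\br H&>\eps-c\eta^{-2}\eps^2,\label{W1}\\
p_i(C,2/\delta)+\br H&>\eps-c\delta\eps^2.\label{W2}
\end{align}
\end{definition}

Note that $0\leq N\leq A_C$ and $0\leq H\leq2m\eta A_C$.

\begin{lemma}\label{local}
There is a constant $c_1\geq1$, depending only on $m$, with the following property. Suppose that $\pi_j<3\eps$ for all $j\in I$, and that $\Theta(L,\nu)>\eps-\delta\eps^2$ for some valuation $\nu$ with $\nu(L)>0$. Then some index has a $c_1$-witness.
\end{lemma}

\begin{proof}
Let $J=\{j\mid\nu(A_j)>0\}$, so that $|J|\leq m$. Choose rational numbers $0<y_j\leq\nu(A_j)$, $j\in J$, whose sum $s$ is so close to $\nu(L)$ that
\begin{equation}\label{fail}
\frac12\int_0^2\Phi_\nu(ts)\,dt>\eps-\delta\eps^2.
\end{equation}
Put $C=\{j\mid y_j\geq\eta s\}$, $s_0=\sum_{j\in C}y_j\geq s/2$ and $\omega_j=y_j/s_0$. This is a pattern with $\nu(N)\geq s_0$ and $\nu(H)\geq s-s_0$. By \eqref{minmax}, $N$ has size $O(\eps/\eta)$ and $H$ has size $O(\eps)$. Applying \eqref{phivol} and Lemma \ref{morse} to $t(N+H)$ gives
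\[
\Phi_\nu(ts)\leq t\br{N+H}+O(\eta^{-2}\eps^2).
\]
Together with \eqref{fail}, this proves \eqref{W1}.

For \eqref{W2}, write $A=A_C$ and put
\[
C^*=\{i\in C\mid\omega_i\geq\delta\},\qquad\Omega=\sum_{i\in C^*}\omega_i\geq1-m\delta,\qquad u=2/\Omega.
\]
For $0\leq t\leq2$ let
\[
G_t=\min\Bigl\{\sum_{j\in C}b_jA_j\Bigm|0\leq b_j\leq u,\ \sum_{j\in C}\omega_jb_j\geq t\Bigr\}.
\]
Work on a model where the $A_j/\omega_j$ are locally comparable. Near each point the minimum is attained by a single vector $b$, obtained by filling the coordinates in increasing order of $A_j/\omega_j$. Hence $G_t$ is a divisor with $\nu(G_t)\geq ts_0$ and $0\leq G_t\leq tA$. Moreover $M_t=uA-G_t$ is a maximum of nef divisors, so it is nef, and $G_t$ has size $O(\eps)$.

Since $0\leq H\leq 2m\eta A$, we have $\br{HG}=O(\eta\eps^2)$ for every $G$ of size $O(\eps)$. So \eqref{phivol} and Lemma \ref{morse}, applied to $G_t+tH$, give
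\begin{equation}\label{loc1}
\Phi_\nu(ts)\leq\br{G_t}-\tfrac12\br{G_t^2}+t\br H+O(\delta\eps^2).
\end{equation}
Expanding $(L-A)^{n-1}$ shows that
\begin{equation}\label{expand}
\br G=[G]_C+\br{GA}+O(\eps^3)\qquad\text{if }0\leq G\leq2A.
\end{equation}
We have $G_t^2=uG_tA-G_tM_t$ with $u\geq2$, and $\br{G_tM_t}\leq t\br{AM_t}\leq tu\br{A^2}$. As $u=2+O(\delta)$, it follows that
\begin{equation}\label{loc2}
\br{G_t}-\tfrac12\br{G_t^2}\leq[G_t]_C+t\br{A^2}+O(\delta\eps^2).
\end{equation}

Put $\kappa=2/\delta$. We claim that
\begin{equation}\label{loc3}
\frac12\int_0^2G_t\,dt\leq\sum_{i\in C^*}\frac{\omega_i}\Omega\min(A,\kappa A_i).
\end{equation}
Let $x_j$ be the coefficient of a given prime divisor in $A_j$, and let $x=\sum_{j\in C}x_j$. Put $Z=\{i\in C^*\mid\kappa x_i<x\}$ and $z=\sum_{i\in Z}\omega_i$. In the definition of $G_t$, take $b_j=u$ on $Z$ and $b_j=(t-uz)^+/(1-z)$ on $C\setminus Z$; the latter set is empty if $z=1$. Since $\frac12\int_0^2(t-uz)^+dt=(1-z/\Omega)^2$ and $1-z\geq 1-z/\Omega$, the coefficient on the left of \eqref{loc3} is at most
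\[
u\sum_{i\in Z}x_i+(1-z/\Omega)x.
\]
This is at most the coefficient on the right, because $u\leq\kappa\omega_i/\Omega$ for $i\in C^*$.

Finally, $(A-\kappa A_i)^+\geq\sum_{j\in C}(A_j-\kappa A_i)^+$. With \eqref{expand} for $G=A$, this gives
\[
[\min(A,\kappa A_i)]_C+\br{A^2}\leq p_i(C,\kappa)+O(\eps^3).
\]
Combining this with \eqref{fail}, \eqref{loc1}, \eqref{loc2} and \eqref{loc3}, we obtain
\[
\eps\leq\sum_{i\in C^*}\frac{\omega_i}\Omega\,p_i(C,\kappa)+\br H+O(\delta\eps^2).
\]
Thus \eqref{W2} holds for some $i\in C^*$.
\end{proof}

To use the hypothesis that at most $m$ of the divisors meet, we construct a random valuation. Since $A_j^2\equiv0$, the numbers $\Prob(B)=\br{A^B}$ form a probability distribution on the $n$-element subsets $B$ of $I$. For the same reason, $\br{A^J}$ is the probability that $J\subset B$, and
\begin{equation}\label{bracket}
[G]_C=\sum_{|B'|=n-1,\ B'\cap C=\emptyset}\br{GA^{B'}}.
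\end{equation}
Let $t=(t_l)_{l\in I}$ be a vector of positive numbers. Choose $B$ at random, and give the purely transcendental field $K_B$ the monomial valuation in which $f_l$ has value $-t_l/a_l$. Extend this valuation to an algebraic closure of $K_B$, and pull it back by a uniformly random $K_B$-embedding of $K$. The result is a random valuation $\nu$ with $\nu(A_l)=t_l$ for all $l\in B$. We write $\Prob_t$ for the joint distribution of $B$ and $\nu$, and $B-j$ for $B\setminus\{j\}$.

The next lemma says that if $j\in B$ and $D_i$ contains most of $D_j$, then $\nu$ is likely to be centered on $D_i$.

\begin{lemma}\label{hit}
Let $i\neq j$, let $\kappa>0$ be rational, and put $G=(A_j-\kappa A_i)^+$. For every $t$ there are numbers $Z(B',l)\geq0$, indexed by the $(n-1)$-element sets $B'\ni j$ and the indices $l\notin B'$, such that
\[
\sum_lZ(B',l)=O\bigl(\kappa\br{A_iA^{B'}}\bigr)
\]
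and such that, for every $n$-element set $B\ni j$,
\[
\Prob_t\bigl(B,\ \nu(D_i)=0\bigr)\leq\br{GA^{B-j}}+\sum_{l\in B-j}\frac{t_l}{t_j}Z(B-l,l).
\]
In particular, the sum of all the $Z(B',l)$ is $O(\kappa\pi_i\pi_j)$.
\end{lemma}

\begin{proof}
We need only consider sets $B\ni j$ with $\Prob(B)>0$. For $U\subset B-j$, let $v_{B,U}$ be the monomial valuation of $K_B$ obtained by replacing $t_l$ by $0$ for all $l\notin U\cup\{j\}$. Let $E(B,U)$ be $\Prob(B)$ times the mean of $\nu(G)$, where $\nu$ is constructed from $v_{B,U}$ as above. If $\nu(D_i)=0$, then $\nu(G)=t_j$. So the probability in question is at most $E(B,B-j)/t_j$.

The extensions of $v_{B,\emptyset}$ correspond to the poles of $f_j$ on the curve over $K_{B-j}$ with function field $K$. Since $G$ is supported on $D_j$, we get
\[
E(B,\emptyset)=t_j\br{GA^{B-j}}.
\]
It remains to estimate the change in $E(B,U)$ when one element $l$ is added to $U$.

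Choose a positive integer $r$ such that $\alpha=ra_j$ and $\beta=r\kappa a_i$ are integers. For general constants $\lambda_1,\lambda_2,\lambda_3\in k$, the function
\[
g=\frac{f_i^\beta+\lambda_1}{f_i^\beta+\lambda_2f_j^\alpha+\lambda_3}
\]
satisfies $\nu(g)=r\nu(G)$ for all the finitely many extensions $\nu$ of the valuations $v_{B,U}$. Writing $a^B=\prod_{l\in B}a_l$, we therefore have
\[
E(B,U)=\frac{n!\,a^B}{rL^n}\,v_{B,U}(\Nm_{K/K_B}g).
\]

Let $B'=B-l$ with $l\neq j$, and let $U\subset B'-j$. The restriction of $v_{B,U}$ to $K_{B'}$ depends only on $B'$ and $U$. Fix an extension $v$ of it to $\overline{K_{B'}}$. Let $\Gamma$ be the geometric generic fiber of the morphism $(f_b)_{b\in B'}$. It is a nonsingular projective curve over $\overline{K_{B'}}$, possibly disconnected, and
\[
\Nm_{K/K_B}g=c\prod_{x\in\Gamma,\ f_l(x)\neq\infty}(f_l-f_l(x))^{\ord_xg}
\]
with $c$ constant. If $f_l$ is given the value $-\tau\leq0$, then this norm has value
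\[
v(c)+\sum_{f_l(x)\neq\infty}\ord_xg\cdot\min\{-\tau,v(f_l(x))\}.
\]
Let $z_U(l)$ be the sum of $|\ord_xg|$ over the points $x\in\Gamma$ with $f_l(x)=\infty$ or $v(f_l(x))<0$. Since $\sum_{x\in\Gamma}\ord_xg=0$, the slopes of the displayed function of $\tau$ are at most $z_U(l)$ in absolute value. Hence
\[
|E(B,U\cup\{l\})-E(B,U)|\leq t_l\,\frac{n!\,a^{B'}}{rL^n}\,z_U(l).
\]
If $x$ is counted in $z_U(l)$, then its specialization under $v$ lies on $D_l$. So each $x$ is counted for at most $m$ values of $l$. As $f_j$ is constant on $\Gamma$,
\[
\sum_lz_U(l)\leq m\sum_{x\in\Gamma}|\ord_xg|\leq4m\beta\deg(D_i|_\Gamma).
\]
The numbers $Z(B',l)=\frac{n!\,a^{B'}}{rL^n}\sum_{U\subset B'-j}z_U(l)$ now have the required properties. The last assertion follows from \eqref{hodge}.
\end{proof}

Call an index $i$ \emph{heavy} if $\pi_i\geq2\eps$, and \emph{saturated} if it is heavy or has a $2c_1$-witness. The following lemma is the main step.

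\begin{lemma}\label{global}
If $|I|=2dm+1$, then for every choice of weights some index is not saturated.
\end{lemma}

\begin{proof}
Note that $|I|\eps=m+\eps$. Suppose that every index is saturated. For heavy $i$ take the pattern with $J=C=\{i\}$, and for every other $i$ choose a $2c_1$-witness. Denote the resulting data by $J_i$, $C_i$, $\omega^i_j$, $N_i$ and $H_i$, and put $h_i=\br{H_i}$. For heavy $i$ we have $N_i=A_i$, $h_i=0$ and $p_i(C_i,\kappa)=\pi_i$. So \eqref{W1} and \eqref{W2} hold for every $i$, with $c=2c_1$. Since $h_i=O(\eta\eps)$, we have
\begin{equation}\label{core}
\br{N_i}\geq\eps/2,\qquad A_i\geq\delta N_i,\qquad A_j\geq\eta N_i\quad(j\in C_i).
\end{equation}

\emph{Step 1: a first-order inequality.}
Call a pair $(i,j)$ \emph{admissible} if $\pi_i,\pi_j<3\eps$ and $j\notin C_i$. We claim that there is a constant $c_2=c_2(m)$ with the following property. Assign any positive rational number $\kappa_{ij}$ to each admissible pair, and put
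\[
e_{ij}=\max\bigl\{0,\ \br{\min(A_j,\kappa_{ij}A_i)}-c_2(1+\delta\kappa_{ij})\eps^2\bigr\}.
\]
Then for every rational $\kappa\geq1$,
\begin{equation}\label{first}
\sum_ip_i(C_i,\kappa)+2^{-m}\sum_{(i,j)}e_{ij}\leq m+c_2\kappa\eps/\delta.
\end{equation}

To see this, choose the $t_l$ independently and uniformly from $\{1,1/\delta\}$, and then choose $B$ and $\nu$. If $i$ is not heavy, then $|B\cap C_i|=1$ with probability at least $\br{A_{C_i}}-\br{A_{C_i}^2}$. Lemma \ref{hit} and \eqref{bracket} then show that
\[
\Prob\bigl(|B\cap C_i|=1,\ \nu(D_i)>0\bigr)\geq p_i(C_i,\kappa)-O(\kappa\eps^2/\delta).
\]
For heavy $i$ this holds with no error term.

For an admissible pair $(i,j)$, consider the event that $B\cap C_i=\emptyset$, that $\nu(D_i)>0$, and that $j$ is the unique element of $B$ with $t_j=1/\delta$. The probability that $B$ contains $j$ and meets $C_i$ is $O(\eps^2)$. Apply Lemma \ref{hit} with $t_j=1/\delta$ and all other $t_l=1$. It shows that our event has probability at least
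\[
2^{-n}\Bigl(\pi_j-\br{(A_j-\kappa_{ij}A_i)^+}-O(\eps^2)-O(\delta\kappa_{ij}\eps^2)\Bigr),
\]
and hence at least $2^{-m}e_{ij}$. For fixed $i$, all the events considered are disjoint, and they all imply $\nu(D_i)>0$. Every valuation has $\nu(D_i)>0$ for at most $m$ indices $i$. Summing over $i$ gives \eqref{first}.

\emph{Step 2: the terms $h_i$ are negligible.}
By \eqref{W2},
\begin{equation}\label{lower0}
\sum_ip_i(C_i,2/\delta)\geq m+\eps-O(\delta\eps)-\sum_ih_i.
\end{equation}
So \eqref{first} gives, for every choice of the $\kappa_{ij}$,
\begin{equation}\label{slack}
\sum_{(i,j)}e_{ij}=O\Bigl(\sum_ih_i+\eps/\delta^2\Bigr).
\end{equation}
Let $j\in J_i\setminus C_i$. Write $\omega=\omega^i_j\leq2\eta$ and $h_{ij}=\br{\min(A_j,\omega N_i)}$.

If $i\notin C_j$, then $(j,i)$ is admissible, and we take $\kappa_{ji}=\delta/\omega$. Since $N_i\leq A_i/\delta$,
\[
h_{ij}\leq\frac\omega\delta\br{\min(A_i,\kappa_{ji}A_j)}\leq2\delta^3e_{ji}+O(\delta\eps^2).
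\]
If $i\in C_j$, we use the admissible pair $(i,j)$ with $\kappa_{ij}=1/\eta$. By \eqref{core} we have $\min(A_j,A_i/\eta)\geq\delta N_j$, so $e_{ij}\geq\delta\eps/3$. Hence $h_{ij}=O(\eta\eps)=O(\delta^3e_{ij})$.

Apply \eqref{slack} to the two cases separately. There are $O(1/\eps)$ terms $h_{ij}$, so $\sum h_i=O(\delta^3\sum h_i+\delta\eps)$. As $\delta$ is small, this gives $\sum h_i=O(\delta\eps)$. From now on write $p_i=p_i(C_i,1/\eta)\geq p_i(C_i,2/\delta)$. For $\delta$ small enough, \eqref{lower0} yields
\begin{equation}\label{lower}
\sum_ip_i\geq m+\eps/2.
\end{equation}
We fix such a $\delta$ for the rest of the proof.

\emph{Step 3: the sets $C_i$ almost form a partition.}
We have $p_i\geq\eps-h_i-O(\eps^2)$ by \eqref{W2}, and $\sum p_i\leq m+O_\delta(\eps)$ by \eqref{first}. Hence
\begin{equation}\label{tight}
\sum_i|p_i-\eps|=O_\delta(\eps).
\end{equation}
In particular there are $O_\delta(1)$ heavy indices, and $\pi_i=O_\delta(\eps)$ for all $i$.

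Call a pair $(l,j)$ \emph{bad} if $l,j\in C_i$ for some $i$, but $j\notin C_l$. A bad pair is admissible, and with $\kappa_{lj}=1$ it has $e_{lj}\geq\eta\eps/3$ by \eqref{core}. By \eqref{slack} there are $O_\delta(1)$ bad pairs. Call an index \emph{exceptional} if it is heavy or occurs in a bad pair, and call $i$ \emph{regular} if $C_i$ contains no exceptional index. Put
\[
w_l=\#\{i\mid l\in C_i\}\geq1.
\]
If $l\in C_i$, then either $i\in C_l$ or $(l,i)$ is bad. It follows that $W=\max_lw_l=O_\delta(1)$, and that all but $O_\delta(1)$ indices are regular.

Let $i$ be regular and let $l\in C_i$. Since $l$ is not exceptional, $C_i\subset C_l$. In particular $i\in C_l$, and since $i$ is not exceptional, $C_l\subset C_i$. Thus $C_l=C_i$, and $l$ is regular. Moreover, $l\in C_{i'}$ holds exactly when $i'\in C_l$. So
\begin{equation}\label{cluster}
C_l=C_i\quad\text{and}\quad w_l=w_i=|C_i|\qquad(i\text{ regular},\ l\in C_i).
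\end{equation}

We next show that
\begin{equation}\label{deficit}
\Delta:=\sum_i\bigl(\br{A_{C_i}}-p_i\bigr)=\sum_i\sum_{j\in C_i}[(A_j-A_i/\eta)^+]_{C_i}=O_\delta(\eps).
\end{equation}
The indices that are not regular contribute $O_\delta(\eps)$. Let $j$ be regular. For $i,l\in C_j$ we have $A_i/\eta\geq N_j$, and therefore
\begin{equation}\label{residual}
(A_l-A_i/\eta)^+\leq A_l-\omega^j_lN_j.
\end{equation}
Put $R_j=A_j-\omega^j_jN_j$. Taking $i=j$ in \eqref{residual} and summing over $l\neq j$ gives $p_j\geq\br{R_j}+\br{N_j}$. By \eqref{W1},
\[
\br{R_j}\leq p_j-\eps+h_j+O_\delta(\eps^2).
\]
So $\sum\br{R_j}=O_\delta(\eps)$ by \eqref{tight}. Taking $l=j$ in \eqref{residual} and using \eqref{cluster}, we obtain \eqref{deficit}.

\emph{Step 4: a second-order inequality.}
Put $w(B)=\sum_{j\in B}w_j=\sum_i|B\cap C_i|$, and let $\cB$ be the family of $n$-element sets with $w(B)>m$. Put
\[
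\Xi=\sum_{B\in\cB}(w(B)-m)\Prob(B),\qquad Y=\sum_{i\text{ regular}}\ \sum_{j\in C_i-i}\Prob\bigl(B\in\cB,\ \{i,j\}\subset B\bigr).
\]
The mean of $w(B)$ is $\sum_i\br{A_{C_i}}=\sum_ip_i+\Delta$. So \eqref{lower} gives
\begin{equation}\label{xi1}
\Xi\geq\Delta+\eps/2.
\end{equation}
We claim that for every $T\geq1$,
\begin{equation}\label{xi2}
\Xi\leq\Delta+O_\delta\bigl(\eps/T+T^W(Y+\eps^2)\bigr).
\end{equation}

For every $B$ and every valuation $\nu$ we have
\[
w(B)-m\leq\#\{i\mid|B\cap C_i|=1,\ \nu(D_i)=0\}+\sum_{i:\,|B\cap C_i|\geq2}|B\cap C_i|.
\]
Integrate this over the event $B\in\cB$ with respect to $\Prob_t$, where $t_l=T^{-w_l}$. By \eqref{cluster}, the last sum contributes $O_\delta(Y+\eps^2)$. To the first term on the right apply Lemma \ref{hit} with $\kappa=1/\eta$, for each $i$ and each $j\in C_i-i$. By \eqref{bracket}, the main terms add up to at most $\Delta$. The error terms are $T^{w_j-w_l}Z(B-l,l)$ with $B\in\cB$, and we divide them into three groups.

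The terms with $w_l>w_j$ contribute $O_\delta(\eps/T)$ in total. The terms for which $i$ is not regular contribute $O_\delta(T^W\eps^2)$. In the remaining terms, $i$ is regular and $w_l\leq w_j=w_i$. Fix $i$, $j$ and $B'=B-l$. The sum over $l$ of these terms is $O_\delta(T^W\br{A_iA^{B'}})$. This vanishes if $i\in B'$. Otherwise $\br{A_iA^{B'}}=\Prob(B'\cup\{i\})$. The set $B'\cup\{i\}$ contains $i$ and $j$, and it belongs to $\cB$ because $w(B'\cup\{i\})\geq w(B)$. So the third group contributes $O_\delta(T^WY)$. This proves \eqref{xi2}.

\emph{Step 5: conclusion.}
By \eqref{hodge} we have $Y=O(\eps)$. Taking $T=1$ in \eqref{xi2} and using \eqref{deficit}, we get $\Prob(\cB)\leq\Xi=O_\delta(\eps)$. We use this to improve the bound for $Y$. We may assume that $n\geq2$, since otherwise $Y=0$.

For $1\leq u\leq W$ put $L_u=\sum_{w_j=u}A_j$. Consider a tuple $(u,u_3,\ldots,u_n)$ of such integers with $2u+u_3+\cdots+u_n>m$, and put
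\[
\Pi=L_{u_3}\cdots L_{u_n},\qquad\Lambda=\br{L_u^2\Pi},\qquad x_i=\br{A_iL_u\Pi}.
\]
Then $\sum_{w_i=u}x_i=\Lambda\leq n!\,\Prob(\cB)=O_\delta(\eps)$. By \eqref{cluster}, $Y$ is at most the sum, over the $O_\delta(1)$ tuples, of the quantities
\[
Y'=\sum_{\substack{i\text{ regular}\\ w_i=u}}\ \sum_{j\in C_i-i}\br{A_iA_j\Pi}.
\]
If $\Lambda=0$, then $Y'=0$. Otherwise each term of $Y'$ is at most $2x_ix_j/\Lambda$ by Theorem \ref{ineq}(a), and it is $O(\eps^2)$ by \eqref{hodge}. The geometric mean of these two bounds is $O(\eps(x_i+x_j)/\sqrt\Lambda)$. Each index occurs in at most $2m$ terms, so $Y'=O(\eps\sqrt\Lambda)$. Thus $Y=O_\delta(\eps^{3/2})$.

Now \eqref{xi1} and \eqref{xi2} give
\[
\tfrac12=O_\delta\bigl(1/T+T^W\eps^{1/2}\bigr).
\]
This is false if we first choose $T$ large and then take $d$ large, both in terms of $m$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}]
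Let $\Sigma$ be the simplex of vectors $a\in\mathbb{R}_{\geq0}^I$ with $\sum a_i=1$. Let $\Sigma_i$ be the closure of the set of positive rational $a\in\Sigma$ for which $i$ is not saturated. By Lemma \ref{global}, the $\Sigma_i$ cover $\Sigma$. A partition of unity subordinate to their $1/r$-neighborhoods is a continuous map $\Sigma\to\Sigma$, and it has a fixed point by Brouwer's theorem. Let $a^0$ be a limit point of these fixed points as $r\to\infty$. Then
\[
a^0\in\Sigma_i\quad\text{for all }i\in F:=\{i\mid a^0_i>0\}.
\]
Choose rational numbers $b_i$, $i\in F$, with $|b_i/a^0_i-1|<\eps^3$, and put $L_F=\sum_{i\in F}b_iD_i$. We show that the system $(f_i)_{i\in F}$ in $K_F$, with the weights $b$, has the required property for $\theta=\eps-\delta\eps^2$.

Fix a pattern with $J\subset F$. The conditions for a witness involve only the quantities
\begin{equation}\label{quant}
\pi_j,\qquad\br N,\qquad\br H,\qquad[A_j]_C,\qquad[\min(A_j,2A_i/\delta)]_C.
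\end{equation}
We claim that if the positive rational vector $a$ is close enough to $a^0$, then their values for $(K,a)$ and for $(K_F,b)$ differ by $O(\eps^3)$.

Let $\tilde a$ be obtained from $a$ by replacing the coordinates in $F$ by $b$. Each quantity in \eqref{quant} is $O(1)$, and it is a quotient of two functions of the weights that are nondecreasing and homogeneous of degree $n$. So passing from $a$ to $\tilde a$ changes it by $O(\eps^3)$. It now suffices to show that its value for $(K,\tilde a)$ tends to its value for $(K_F,b)$ as $a\to a^0$.

Put $L'=\sum_{j\notin F}a_jD_j$, and let $r$ be the transcendence degree of $K_F$. The value for $(K,\tilde a)$ has the form
\[
\frac{n\,G(M+L')^{n-1}}{(L_F+L')^n},
\]
where $G$ is a fixed divisor of $K_F$ with $0\leq G\leq L_F$, and $M$ is $L_F$ or $L_F-A_C$. Expand the numerator and the denominator. Terms with more than $r$ factors from $K_F$ vanish. Terms with $l<r$ such factors are bounded by a constant times $L_F^l(L')^{n-l}$, which is $o((L_F+L')^n)$. Indeed, if a transcendence basis $B$ has fewer than $r$ elements in $F$, then one of its elements outside $F$ can be exchanged for an element of $F$, and this multiplies $\prod_{j\in B}\tilde a_j$ by a factor tending to infinity. By the projection formula, the quotient of the terms with exactly $r$ factors from $K_F$ is $r\,GM^{r-1}/L_F^r$, computed on a model of $K_F$. This proves the claim.

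Let $j\in F$. Since $a^0\in\Sigma_j$, the claim, for the pattern $J=C=\{j\}$, gives $\pi_j\leq2\eps+O(\eps^3)$ for $(K_F,b)$. It then gives the same bound for $(K,a)$ for all $a$ near $a^0$. Suppose that $\Theta(L_F,\nu)>\eps-\delta\eps^2$ for some valuation $\nu$ of $K_F$ with $\nu(L_F)>0$. By Lemma \ref{local}, some $i\in F$ has a $c_1$-witness for $(K_F,b)$. By the claim, the same pattern is a $2c_1$-witness for $i$ for $(K,a)$, for all positive rational $a$ near $a^0$. This contradicts $a^0\in\Sigma_i$.
\end{proof}

\section{An example and open questions}\label{sopen}

The following standard example (compare \cite{L09,L14}) shows that Theorem \ref{main} and Corollary \ref{cor} are sharp for all $d$ and $m$.

\begin{example}\label{sharp}
Choose $2d$ distinct rational points on a line $\ell\subset\mathbb{P}^m$, and $m$ general hyperplanes through each of them. The resulting $2dm$ hyperplanes are in general position. Let $D$ be their sum. Let $\phi$ be a function of degree $d$ on $\ell$ with zeros at $d$ of the chosen points and poles at the other $d$. Then $\phi:\ell\setminus\Supp D\to\mathbb{G}_m$ is finite. For $S$ large enough, $\phi^{-1}(\mathcal{O}_{k,S}^*)$ is an infinite set of $(D,S)$-integral points of degree at most $d$ \cite[\S 4]{L16}.
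\end{example}

Our proof needs $1/d$ to be small compared with the constants in Lemma \ref{global}, and we have not tried to optimize these constants.

\begin{question}
Can $d_0(m)$ be taken to be polynomial in $m$? Conjecture \ref{conj} asserts that $d_0(m)=1$ suffices.
\end{question}

The margin in \eqref{lower} comes from the fact that $q-2dm$ is a positive integer. For this reason the argument does not give a sharp quantitative statement. Let $m_{D,S}$ and $h_D$ denote the proximity function and the height attached to a divisor $D$.

\begin{question}
Let $D_1,\ldots,D_q$ be ample effective divisors, at most $m$ of which pass through any point, and let $d$ be large in terms of $m$. Given $\gamma>0$, does the inequality
\[
\sum_{i=1}^q\frac{m_{D_i,S}(P)}{h_{D_i}(P)}\leq2dm+\gamma
\]
hold for all but finitely many points $P\notin\bigcup_i\Supp D_i$ of degree at most $d$?
\end{question}

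\end{document}
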